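\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{co}{Corollary}
\newtheorem*{pr}{Proposition}
\theoremstyle{remark}
\newtheorem*{re}{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Lh}{\widehat L}\newcommand{\HH}{\mathfrak H}
\newcommand{\cl}{\mathcal}\newcommand{\GG}{\cl G}
\newcommand{\SL}{\operatorname{SL}_2}\newcommand{\GL}{\operatorname{GL}_2}
\newcommand{\st}{\operatorname{st}}\newcommand{\fin}{\mathrm{fin}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}\renewcommand{\phi}{\varphi}

\begin{document}
\title[A finiteness theorem for integral modular forms]
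{A finiteness theorem for integral modular forms of a given weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finiteness theorem for modular forms of a given weight and
arbitrary level, with no hypothesis on their zeros. If the Fourier
coefficients at all cusps are cyclotomic integers and the Petersson norm,
averaged over conjugates, is bounded, then the form is a sum of boundedly
many products of a root of unity, a form from a finite list, and theta
constants. We deduce that the weight and the norm of such a form on
$\Gamma_0(N)$ bound its level, and that modular functions with boundedly
many polar terms at each cusp lie in finitely many families.
\end{abstract}
\maketitle

\section{Introduction}

Let $\HH$ be the upper half plane. Put $e(t):=e^{2\pi it}$ and
$q^\alpha:=e(\alpha\tau)$ for $\tau\in\HH$. Dedekind's function
\begin{equation}
\eta(\tau):=q^{1/24}\prod_{n\ge1}(1-q^n)
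\end{equation}
has weight $1/2$ and does not vanish on $\HH$. Zagier conjectured (see
\cite{Za}) and Mersmann proved \cite{Me} that the holomorphic quotients
$\prod\eta(d\tau)^{X_d}$ of a given weight arise from a finite list by
rescaling and multiplication. Bhattacharya \cite{Bh} found a short proof.
The force of this theorem is that the level is not fixed. Related work
treats factorizations of eta quotients \cite{GY}, families of theta blocks
\cite{GSZ} and automorphic products of singular weight \cite{LW}. All of it
concerns infinite products. Here we ask for a finiteness theorem, uniform
in the level, which applies to modular forms with arbitrary zeros.

By a \emph{modular form of weight $k/2$} we mean a function $f$,
holomorphic on $\HH$ and at the cusps, such that $f/\eta^k$ is invariant
under some $\Gamma(N)$. We call $f$ \emph{integral} if, for every
$\gamma\in\SL(\Z)$, the Fourier coefficients of $(f/\eta^k)\circ\gamma$
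are cyclotomic integers. The group $\GG:=\GL(\Zh)$ acts on the right on
modular functions with cyclotomic coefficients \cite[Ch.~6]{Sh}. Under
this action $\SL(\Z)$ acts by composition, and $\operatorname{diag}(1,t)$
acts on the coefficients by $\sigma_t:\zeta\mapsto\zeta^t$. The
\emph{conjugates} of $f$ are the forms $f^g:=\eta^k(f/\eta^k)^g$. We put
\begin{equation}\label{norm}
\|f\|^2:=\E_{g\in\GG}\int_{\cl F}|f^g(\tau)|^2
\min(\operatorname{Im}\tau,1)^{k/2}\,d\mathrm{vol}(\tau),
\end{equation}
where $\E$ denotes the mean, $\cl F$ is the usual fundamental domain of
$\SL(\Z)$ and $\mathrm{vol}$ is hyperbolic area. For a cusp form,
$\|f\|^2$ is at most the mean square of the Petersson norms of its
conjugates, in the normalization which is independent of the level. The
minimum in (\ref{norm}) only serves to admit noncuspidal forms.

The theta constants
\begin{equation}
\theta_m[a,b](\tau):=\sum_{n\in\Z}e(bn)\,q^{m(n+a)^2}
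\qquad(m\in\N,\ a,b\in\Q)
\end{equation}
have bounded norm when $m$ is fixed, although their levels are unbounded.
We show that they and the roots of unity are the only obstruction to
finiteness.

\begin{theorem}\label{main}
For every integer $k\ge0$ and every $B>0$ there are an integer $C$ and a
finite set $\cl L$ of modular forms with the following property. Every
integral modular form $f$ of weight $k/2$ with $\|f\|\le B$, of any level,
is a sum of at most $C$ terms
\begin{equation}\label{mono}
\zeta\cdot h\cdot\theta_{m_1}[a_1,b_1]\cdots\theta_{m_d}[a_d,b_d],
\end{equation}
where $\zeta$ is a root of unity, $0\le d\le k$, $h\in\cl L$ has weight
$(k-d)/2$, $m_j\le C$ and $a_j,b_j\in\Q$.
\end{theorem}

Conversely, the conjugates of such sums are uniformly bounded on $\cl F$,
by the transformation law of theta functions. So Theorem~\ref{main}
characterizes the bounded sets of integral forms. It also shows that the
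norm bounds each Fourier coefficient at each cusp, independently of the
level. On $\Gamma_0(N)$ the theta families disappear, and we get a bound
for the level, as in Mersmann's theorem.

\begin{theorem}\label{gzero}
Given $k$ and $B$, there is an $M$ with the following property. If $f$ is
an integral form of weight $k/2$ with $\|f\|\le B$ which transforms with
some multiplier system on some $\Gamma_0(N)$, then $f/\eta^k$ is invariant
under $\Gamma(M)$. In particular, only finitely many such $f$ have
coefficients in $\Z$.
\end{theorem}

In the next consequence, the hypothesis concerns only principal parts.

\begin{theorem}\label{polar}
Let $n\in\N$ and let $F$ be a modular function on a congruence subgroup,
holomorphic on $\HH$. Suppose that for each $\gamma\in\SL(\Z)$ the
principal part of $F\circ\gamma$ is a sum of at most $n$ terms
$\zeta q^{-\alpha}$, with $\zeta$ a root of unity and $0<\alpha\le n$.
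Then for some constant $c$, the form $\eta^{24n}(F-c)$ is a sum of at most
$C$ terms $(\ref{mono})$, where $C$ and $\cl L$ depend only on $n$.
\end{theorem}

For $k=0$, Theorem~\ref{main} is the theorem of Loxton \cite{Lo}, based on
work of Cassels \cite{Ca}, that a cyclotomic integer with small conjugates
is a short sum of roots of unity. We use it as an input. For $k=1$ the
closest result is that of Serre and Stark \cite{SS}, by which all forms of
weight $1/2$ are theta series. The prototype of Theorem~\ref{polar} is
Thompson's finiteness theorem for groups of genus zero \cite{Th}, which
covers functions with a single simple pole. Petersson norms of integral
forms of fixed level and growing weight are studied in \cite{CGS}.
Theorem~\ref{main} is an additive counterpart of Mersmann's theorem. It
does not contain that theorem, because rescaling destroys integrality.
Our proof is by compactness and gives no explicit bounds.

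\begin{re}
Integrality at $\infty$ alone is not enough, as $\eta(N\tau)^{24}$ shows.
Nor can the exponent $2$ in (\ref{norm}) be lowered. Indeed, let $N=6^n$
and let $g_a$ be the Siegel functions \cite{KL}. The cusp form
$\eta^3/g_{(1/N,0)}$ is integral. Up to roots of unity, its conjugates are
the $\eta^3/g_a$ with $a\in(\Q/\Z)^2$ of order $N$. On $\cl F$ they are
$O(1/\operatorname{dist}(a,\Z^2))$, and this is their true size on compact
sets. So the mean $p$-th power is bounded for each $p<2$, whereas the mean
square grows like $\log N$.
\end{re}

The proof runs as follows. By Loxton's theorem, $f^g$ is close to a short
trigonometric polynomial in either column of $g$. Hence its partial
Fourier transform is nearly a Fourier--Stieltjes transform, so it is
continuous in a suitable topology. Integrality then makes the coefficients
locally constant and the exponents quadratic, and this produces a theta
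function. The interplay of continuity and integrality is modelled on
Cohen's idempotent theorem \cite{Co} and its treatment by Green and Sanders
\cite{GS}. We also borrow Gowers's use of additive quadruples \cite{Go},
the $W$-trick of Green and Tao \cite{GT}, and locally compact models in the
manner of Meyer \cite{Mey} and Hrushovski \cite{Hr}. That almost
periodicity in two directions yields quadratic structure is a principle of
Tao and Ziegler \cite{TZ}.

\section{Notations and the basic facts}

Fix $k$ and put $\kappa:=k/24$. Let $\cl O_k$ be the group of functions
$F=f/\eta^k$ with $f$ integral of weight $k/2$. We write $\|F\|:=\|f\|$
and $\ip F{F'}_\tau:=\E_gF^g(\tau)\overline{F'^g(\tau)}$. We regard
$g\in\GG$ as the pair $(x,y)$ of its columns and write
\[
F^g(\tau)=F(x,y;\tau)=\sum_{\alpha\ge-\kappa}c_\alpha(x,y)q^\alpha .
\]
For $s\in\Zh$ and $t\in\Zh^\times$ we have
\begin{equation}\label{laws}
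F(x,y;\tau)=F(y,-x;-1/\tau),\qquad
c_\alpha(x,sx+ty)=e(\alpha s)\,\sigma_t\,c_\alpha(x,y).
\end{equation}
Here $e$ is defined on the finite adeles $\mathbb A_f$ through
$\mathbb A_f/\Zh=\Q/\Z$. Conversely, a locally constant family of
convergent series of this shape, with cyclotomic integer coefficients and
satisfying (\ref{laws}), is the family of conjugates of an element of
$\cl O_k$.

The column $x$ is uniformly distributed on the compact set $X\subset\Zh^2$
of primitive vectors, which has Haar measure $6/\pi^2$. Measures of subsets
of $X$, and the mean $\E_x$, refer to the probability measure on $X$. Given
$x$, choose $y_0$ with $\det(x,y_0)=1$. Then $y$ is uniformly distributed
on $Y_x:=\Zh x+\Zh^\times y_0$. Define $x^\perp$ by
$x^\perp\cdot y=\det(x,y)$. An element $\rho\in(\Q/\Z)^2$ satisfies
$\rho\cdot x=0$ if and only if it lies in $(\Q/\Z)x^\perp$. If $\rho$ has
order $n$, the evaluation of Ramanujan sums gives
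\begin{equation}\label{raman}
\E_{y\in Y_x}e(\rho\cdot y)=
\begin{cases}\mu(n)/\phi(n)&\text{if }\rho\cdot x=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
This is at most $1/w$ in absolute value if $w!\,\rho\ne0$.

For a cyclotomic integer $c$, put $\cl M(c):=\E_t|\sigma_tc|^2$. The
inequalities between the means give
\begin{equation}\label{gap}
1\le\E_t|\sigma_tc|\le\cl M(c)\qquad\text{if }c\ne0.
\end{equation}
Loxton's theorem (\cite{Lo}; see also \cite[Theorem~6]{MOS}) states that
$c$ is a sum of roots of unity whose number is bounded in terms of
$\cl M(c)$. Write $c_\alpha(x,y_0)$ as a shortest such sum. By
(\ref{laws}), this gives
\[
c_\alpha(x,y)=\sum_je(r_j\cdot y)\quad(y\in Y_x),\qquad
r_j\in(\Q/\Z)^2,\quad r_j\cdot x\equiv\alpha \pmod 1.
\]
Such an identity persists in a neighbourhood of $x$. So for each $\alpha$
we may choose the $r_j$ to be locally constant on $X$. We call the pairs
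$(\alpha,r_j)$ the \emph{terms at $x$}, with \emph{exponent} $\alpha$ and
\emph{frequency} $r_j$. By minimality, no nonempty subsum vanishes.

Put $M_\alpha(x):=\cl M(c_\alpha(x,y_0))$. By Parseval's identity, the
mean of $\ip FF_\tau$ over the horocycle of height $v$ is
$\E_x\sum M_\alpha(x)e^{-4\pi\alpha v}$. The function $\ip FF_\tau$ is
$\SL(\Z)$-invariant, and a compact subset of $\HH$ meets only finitely many
translates of $\cl F$. Hence
\begin{equation}\label{mass}
\E_x\sum_\alpha M_\alpha(x)e^{-\delta\alpha}\ll_{k,\delta}\|F\|^2
\qquad(\delta>0).
\end{equation}
Exponents which are incongruent modulo $1$ give orthogonal functions on
$Y_x$. So, by Cauchy--Schwarz within each class, we have for $T\ge0$ and
locally uniformly in $\tau$,
\begin{equation}\label{tail}
\E_{y\in Y_x}\Big|\sum_{\alpha>T}c_\alpha(x,y)q^\alpha\Big|^2
\ll\sum_{\alpha>T}M_\alpha(x)|q^\alpha|.
\end{equation}

A \emph{datum} $(L,a,D)$ consists of an even lattice $L$ in Euclidean
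space $\R^d$ (with $d\ge0$), a linear map $a:\Q^2\to L\otimes\Q$, and a
rational $2\times2$ matrix $D$ with $D+D^*=a^*a$. Put $\Lh:=L\otimes\Zh$,
and give $V:=L\otimes\mathbb A_f$ its self-dual measure. For
$\xi\in L\otimes\Q$ and $x\in\Zh^2$, put
\begin{equation}\label{rxi}
\lambda:=\xi-ax\in V,\qquad r(\xi,x):=a^*\xi-D^*x\in(\Q/\Z)^2.
\end{equation}
Then $r(\xi,x)\cdot x=\frac12|\xi|^2-\frac12|\lambda|^2$ in $\Q/\Z$. Let
$\cl S$ be the space of locally constant functions of compact support on
$\GG\times V$. For $\phi\in\cl S$, define
\begin{equation}
\Theta_\phi(x,y;\tau):=\sum_{\xi\in L\otimes\Q}
\phi(x,y,\xi-ax)\,e(r(\xi,x)\cdot y)\,q^{|\xi|^2/2}.
\end{equation}
We define a unitary operator on $L^2(\GG\times V)$ by
$\widehat\phi(y,-x,\lambda'):=\int\phi(x,y,\lambda)e(-\ip\lambda{\lambda'})\,d\lambda$.
Poisson summation gives
\begin{equation}\label{poisson}
\Theta_\phi(x,y;-1/\tau)=(\tau/i)^{d/2}\,\Theta_{\widehat\phi}(y,-x;\tau).
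\end{equation}
Let $\cl V_m\subset L^2(V)$ be the finite dimensional space of functions
which are supported on $m^{-1}\Lh^*$ and periodic modulo $m\Lh$. The
Fourier transform and multiplication by $e(|\lambda|^2/2)$ preserve
$\cl V_m$. Up to the usual eighth root of unity, they define on it the Weil
representation of the lattice $mL$.

In Sections~\ref{fin} and \ref{lems} we work in a nonprincipal ultrapower
over $\N$, and we use the words \emph{standard}, \emph{internal},
\emph{finite} and \emph{infinitesimal} as usual. Thus a finite number is
one represented by a bounded sequence. We denote a set and its ultrapower
by the same symbol. We write $\approx$ for equality up to an infinitesimal,
$\st$ for the real standard part, and $\bar x$ for the standard part of an
element $x$ of a profinite group. ``Almost all'' and ``positive measure''
refer to Loeb measure \cite{Loeb}.

Every lattice in $\R^d$ has a \emph{reduced} basis, that is, a basis with
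$|\sum t_jb_j|\gg_d\max|t_jb_j|$ for all real $t_j$. We call an internal
lattice \emph{fine} if its reduced basis is infinitesimal. Equivalently, it
contains $d$ independent infinitesimal vectors. Equivalently again, its
dual contains no nonzero finite vector.

\section{Comparison of the expansions at two cusps}

In this section everything is standard, $F\in\cl O_k$ and $\|F\|\le B$.
Constants may depend on $k$ and $B$, but not on $F$ or its level. Let
$\Omega:=i+[0,2]\subset\HH$.

Let $X(T,R)$ be the set of $x\in X$ at which there are at most $R$ terms of
exponent at most $T$. By (\ref{mass}) and Loxton's theorem, its measure
tends to $1$ as $R\to\infty$, uniformly in $F$. For $x\in X(T,R)$ and
\emph{all} $y\in\Zh^2$, put $F_{T,R}(x,y;\tau):=\sum e(r\cdot y)q^\alpha$,
where the sum is over these terms. For other $x\in\Zh^2$, put $F_{T,R}:=0$.
The corresponding truncation at the other cusp is
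\[
F'_{T,R'}(x,y;\tau):=F_{T,R'}(y,-x;-1/\tau).
\]
Let $\nu$ be the Haar probability measure on $\GG$. For $W=w!$, let $\nu_W$
be the uniform probability measure on the set of $(x,y)\in\Zh^2\times\Zh^2$
for which $\det(x,y)$ is a unit modulo $W$.

\begin{lem}\label{transfer}
For $\eps>0$ there is a $T(\eps)$ with the following property. For all
$T\ge T(\eps)$ and all $R$, there are $R'$ and $w_0$ such that for
$w\ge w_0$ and $\tau\in\Omega$,
\[
\int_{x\in X(T,R)}|F_{T,R}-F'_{T,R'}|^2\,d\nu_W\le\eps,\qquad
\Big|\int|F_{T,R}|^2\,d(\nu-\nu_W)\Big|\le\eps .
\]
\end{lem}

We draw two consequences first. Let $G:=\Zh^2\times(\Q/\Z)^2$, equipped
with the product of Haar measure and counting measure.

\begin{co}\label{prog}
If $F\ne0$, there are bounded $T$ and $d$, a subset $X'\subset X$, the
frequency $r(x)$ of a term of exponent at most $T$ at each $x\in X'$, and a
set
\[
\cl P=\gamma_0+K+\Big\{\sum_{j\le d}n_j\gamma_j:\ |n_j|\le N_j\Big\}\subset G,
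\]
where $K$ is a compact open subgroup, such that $\cl P$ has measure $\ll1$
and meets the graph $\cl E$ of $r$ in a set of measure $\gg1$.
\end{co}

\begin{proof}
The product of the conjugates of $F$ is a polynomial in $j(\tau)$. So the
least exponent at $x$ has mean at most $0$. Since it is at least $-\kappa$,
it is at most $\kappa+1$ for at least half of all $x$.

Put $c_0:=e^{-4\pi(\kappa+1)}/4$ and $\eps:=c_0/8$. Take
$T\ge\max(T(\eps),\kappa+1)$, and take $R$ such that $X(T,R)$ has measure
at least $3/4$. By Parseval's identity and (\ref{gap}), we have
$\int|F_{T,R}|^2d\nu\ge c_0$ for some $\tau\in\Omega$. Lemma~\ref{transfer}
with $w=w_0$ then gives
$|\int F_{T,R}\overline{F'_{T,R'}}\,d\nu_W|\ge c_0/4$. Number the terms at
each point, and select one index in each factor and one class of $(x,y)$
modulo $W$. We get
\[
\Big|\iint A(x)A'(y)\,e\big(r(x)\cdot y+r'(y)\cdot x\big)\,dx\,dy\Big|\gg1,
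\]
where $|A|,|A'|\le1$ and $A$ is supported on a set $X'$ as in the
statement. For any character $\chi$ of a compact abelian group, we have
\begin{equation}\label{U2}
|\E\,\Psi\chi|^4\le
\E_{x_1+x_2=x_3+x_4}\Psi(x_1)\Psi(x_2)\overline{\Psi(x_3)\Psi(x_4)}.
\end{equation}
Apply this in $x$ and average over $y$. It follows that a proportion $\gg1$
of the quadruples with $x_1+x_2=x_3+x_4$ lie in $X'$ and satisfy
$r(x_1)+r(x_2)=r(x_3)+r(x_4)$.

Choose $N$ such that $Nr=0$ and such that, on $X$, both $r$ and membership
in $X'$ depend only on $x$ modulo $N$. The image of $\cl E$ in
$(\Z/N)^2\times(\Q/\Z)^2$ has at most $N^2$ elements and $\gg N^6$ additive
quadruples. By the Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV}, it
has a subset of size $\gg N^2$ whose sumset has size $\ll N^2$. By
\cite[Theorem~1.1]{GR}, this subset lies in a coset progression of bounded
dimension and size $\ll N^2$. Pull the progression back to $G$, and note
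that $X$ has relative measure at least $6/\pi^2$ in each primitive class
modulo $N$.
\end{proof}

For $x\in X$ and $t\in\Zh^\times$, put
\[
u_{T,W}(x,r;t,\tau):=\sum e(bt)\,q^\alpha ,
\]
where the sum is over the terms $(\alpha,r+bx^\perp)$ at $x$ with
$\alpha\le T$, $b\in\Q/\Z$ and $Wb=0$.

\begin{co}\label{FS}
Let $\eps,T,R$ be as in Lemma~$\ref{transfer}$, and let $w$ be large in
terms of them. For $\tau\in\Omega$ there are complex measures
$m_{x,t,\tau}$ on the dual of $G$, depending only on $x$ and $t$ modulo
$W$, whose Fourier--Stieltjes transforms satisfy
\[
\E_x\E_t\,1_{X(T,R)}(x)\,\sup_r
\big|u_{T,W}(x,r;t,\tau)-\widehat m_{x,t,\tau}(x,r)\big|\le2\sqrt\eps .
\]
Moreover, $\E_x\E_t\|m_{x,t,\tau}\|\le C_1$, where $C_1$ depends only on
$k$ and $B$.
\end{co}

\begin{proof}
Let $\E^{x,t}$ be the mean over all $y\in\Zh^2$ with
$\det(x,y)\equiv t\pmod W$. For $x\in X(T,R)$, we have
$u_{T,W}=\E^{x,t}F_{T,R}\,e(-r\cdot y)$. The measure $\E_x\E_t\E^{x,t}$ is
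at most $2\nu_W$. So the required estimate holds with
$\E^{x,t}F'_{T,R'}\,e(-r\cdot y)$ in place of $\widehat m$.

Fix $y\in X(T,R')$ and $\alpha\le T$. Group the terms of exponent $\alpha$
at $y$ according to the value of $W$ times their frequency. This writes
$c_\alpha(y,-x)$ as $\sum_lc_{\alpha,l}(y,-x)$. On a class of $x$ modulo
$W$, the function $c_{\alpha,l}(y,-x)e(-r\cdot y)$ is a constant multiple
of a character of $(x,r)\in G$. Summing over $\alpha,l$ and averaging over
$y$ defines $m_{x,t,\tau}$. The modulus of $c_{\alpha,l}$ depends only on
$x$ modulo $W$, so its mean may be computed on $Y_y$. For $w\ge R'^2$, we
get from (\ref{gap}) and (\ref{raman})
\[
\sum_l\E_{x\in Y_y}|c_{\alpha,l}|\le\sum_l\E_{x\in Y_y}|c_{\alpha,l}|^2
\le2M_\alpha(y).
\]
Since $|e(-\alpha/\tau)|\ll e^{-\alpha}$ on $\Omega$, the bound for the
masses follows from (\ref{mass}).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{transfer}]
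With $\nu$ in place of $\nu_W$, the first integral is at most $\eps/2$.
Indeed, where $y\in X(T,R')$, the difference $F_{T,R}-F'_{T,R'}$ is a
difference of two tails by (\ref{laws}), and (\ref{mass}) and (\ref{tail})
apply. Elsewhere the integrand is $O(R^2)$, and we choose $R'$ large. After
expanding the squares, it suffices to prove that
\begin{equation}\label{Wtrick}
\int A(x)A'(y)\,e\big(r(x)\cdot y+r'(y)\cdot x\big)\,d(\nu-\nu_W)\ll w^{-1/16}
\end{equation}
for all Borel functions $A,A',r,r'$ with $|A|,|A'|\le1$.

The marginals of $\nu$ and $\nu_W$ have bounded densities. So we may
assume that the integrand is periodic modulo a multiple $N$ of $W$. Modulo
$N$, we have $\nu=\nu'\nu_W$ with $\nu':=\prod_{p\mid N,\,p>w}\nu_p$, where
$\nu_p$ is the indicator function of $\GL(\mathbb F_p)$ normalized to have
mean $1$. Fix the class of $(x,y)$ modulo $W$. Apply (\ref{U2}) first in
$y$ and then in $x$. This bounds the sixteenth power of the mean over that
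class by
\[
\E\prod_{i,j\le4}\big(\nu'(x_i,y_j)-1\big),
\]
where $(x_i)$ and $(y_j)$ run over the additive quadruples in the class.
Any two entries of a quadruple are independent. So each of the sixteen
events $p\mid\det(x_i,y_j)$ has probability $1/p+O(p^{-2})$, and any two of
them occur together with probability $O(p^{-2})$. By inclusion and
exclusion, every subproduct of the $\nu_p(x_i,y_j)$ has mean $1+O(p^{-2})$.
Distinct primes are independent, so every subproduct of the $\nu'(x_i,y_j)$
has mean $1+O(1/w)$. Expanding the product gives (\ref{Wtrick}).
\end{proof}

\section{Proof of the finiteness}\label{fin}

The three theorems rest on the following statement about the ultrapower.

\begin{pr}
Let $F\in\cl O_k$ be nonzero and of finite norm. There is a datum
$(L,a,D)$, with $L$ standard and $L+a\Z^2$ fine, and there is a nonzero
standard finite sum $h(\tau)=\sum_jh_j(\tau)\phi_j$, with the following
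properties.
\begin{enumerate}
\item[(a)] The $\phi_j\in\cl S$ are indicator functions. The $\eta^kh_j$
are modular forms of weight $(k-d)/2$ with cyclotomic integer coefficients.
\item[(b)] The sum $\sum_jh_j\Theta_{\phi_j}$ is the family of conjugates
of an element $P\in\cl O_k$.
\item[(c)] We have $\ip{F-P}{\Theta_\phi}_\tau\approx0$ for all standard
$\phi\in\cl S$ and $\tau\in\HH$.
\item[(d)] We have $\st\|F-P\|<\st\|F\|$.
\end{enumerate}
\end{pr}

\begin{proof}[Proof of Theorem~\ref{main}]
Enumerate the countably many modular forms with cyclotomic coefficients.
For $F\in\cl O_k$, let $\ell(F)$ be the least $n$ such that $\eta^kF$ is a
sum of at most $n$ terms (\ref{mono}), with all $m_j\le n$ and with $h$
among the first $n$ forms. The function $\ell$ is subadditive.

Suppose that the theorem is false. Let $B_0$ be the infimum of those $B$
for which $\ell$ is unbounded on $\{\|F\|\le B\}$. Then the ultrapower
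contains an $F$ with $\st\|F\|\le B_0$ and $\ell(F)$ infinite. Take $P$
from the Proposition. By (d), $\ell(F-P)$ is finite. Choose a standard
sublattice of $L$ which has an orthogonal basis and modulo which all
$\phi_j$ are periodic. Splitting the sum into its cosets, we see that the
value of $\Theta_{\phi_j}$ at $g=1$ is a sum of a standard number of terms
$\zeta\prod\theta_{m_l}[a_l,b_l]$ with standard $m_l$. So $\ell(P)$ is
finite as well, a contradiction.
\end{proof}

Now we fix $F$ as in the Proposition and prepare its proof. Call $x\in X$
\emph{tame} if $\sum M_\alpha(x)e^{-\delta\alpha}$ is finite for every
standard $\delta>0$. By (\ref{mass}), almost all $x\in X$ are tame. At a
tame $x$, the number of terms with exponent below any standard bound is
finite, by Loxton's theorem. For $(x,r)\in G$ with $x$ tame, define
\begin{equation}
u(x,r):=\sum e(b)\,q^{\st\alpha},
\end{equation}
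where the sum is over the terms $(\alpha,r+bx^\perp)$ at $x$ with $\alpha$
finite and $b\in\Q/\Z$ standard. For other $x$, put $u:=0$. Thus $u(x,r)$
is a standard series with cyclotomic integer coefficients $u_\alpha(x,r)$.
Its exponents are congruent modulo $1$ to the standard part of
\[
Q(x,r):=r\cdot x .
\]
We write $[\gamma,\gamma']:=Q(\gamma+\gamma')-Q(\gamma)-Q(\gamma')$ for the
bilinear form of $Q$. By (\ref{raman}), terms whose frequencies have a
nonstandard difference are orthogonal on $Y_x$ up to an infinitesimal.
Hence
\begin{equation}\label{umass}
\sum_r\sum_\alpha\cl M(u_\alpha(x,r))e^{-\delta\alpha}
\le\st\sum_\alpha M_\alpha(x)e^{-\delta\alpha},
\end{equation}
where $r$ runs modulo standard multiples of $x^\perp$. The right side is
integrable in $x$. Applying $\sigma_t$ to the coefficients, we regard
$u(x,r)$ as an element of $L^1(\Pi)$, where $\Pi:=\Zh^\times\times\Omega$.
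The series converges absolutely in this space, by (\ref{gap}) and
(\ref{umass}).

A \emph{scheme} of (standard) dimension $d$ is an internal subgroup
$I\subset\R^d\times G$ whose projection to $\R^d$ has as image a lattice
$\Lambda$ and as kernel a compact open subgroup $K$ of $G$. We write its
elements as $(\xi,\gamma)=(\xi,x,r)$. We normalize Haar measure $\mu$ on
$I$ by counting the points over $x$ and integrating over $x\in\Zh^2$. Let
$I_{\le n}$, $I_\fin$ and $I^0$ be the subsets of $I$ on which
$|\xi|\le n$, $\xi$ is finite, and $x=0$, respectively. We call $I$
\emph{regular} if
\begin{itemize}
\item $\Lambda$ is fine,
\item $I^0_{\le n}$ has finite cardinality for every standard $n$, and
\item $\mu(I_{\le1})$ is not infinitesimal.
\end{itemize}
In that case $\mu(K)/\covol\Lambda$ is finite and not infinitesimal, and
the distribution of $x$ on $I_{\le n}$ has bounded density. Since $K$ is
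topologically generated by four elements, the limit
$\widehat I:=\varprojlim I/nI$ over standard $n$ is a metrizable profinite
group.

We need three lemmas, which are proved in Section~\ref{lems}.

\begin{lem}\label{rigid}
Let $I$ be a regular scheme and let $\gamma_0\in G$. Suppose that
$u(\gamma_0+\gamma)\ne0$ on a subset of $I_\fin$ of positive measure. Then
there are a standard $m\in\N$, a finite symmetric matrix $S$ and a finite
vector $\xi_0$ such that
\begin{equation}\label{exact}
Q(\gamma)\equiv\tfrac12\ip\xi{S\xi},\qquad
[\gamma_0,\gamma]\equiv\ip{\xi_0}\xi\pmod1
\end{equation}
for all $(\xi,\gamma)\in mI$. Moreover, put
$\beta(\xi):=\st(\frac12\ip\xi{S\xi}+\ip{\xi_0}\xi)$. Then, almost
everywhere on $I_\fin$, the series $q^{-\beta(\xi)}u(\gamma_0+\gamma)$ is a
Borel function of the image of $(\xi,\gamma)$ in $\widehat I$.
\end{lem}

For a datum with $L$ standard, let $J$ be the set of pairs
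$(\xi,x)\in(L\otimes\Q)\times\Zh^2$ such that $\xi$ is finite and
$\lambda=\xi-ax$ lies in $m^{-1}\Lh$ for some standard $m$. We measure
subsets of $J$ by counting the points over $x$ and integrating.

\begin{lem}\label{datum}
There is a datum, with $L$ standard and $L+a\Z^2$ fine, and there is a
standard $\rho\in(\Q/\Z)^2$, such that $u(x,r(\xi,x)+\rho)\ne0$ on a subset
of $J$ of positive measure.
\end{lem}

The last lemma is a standard statement. It replaces the valence formula
for forms whose level may be infinite. Let $\cl H$ be the vector space of
series $h=\sum_{\alpha\in\Q,\,\alpha\ge-\kappa}h_\alpha q^\alpha$ with
$h_\alpha\in L^2(\GG\times V)$ such that
\begin{enumerate}
\item[(H1)] $\sum\|h_\alpha\|^2e^{-\delta\alpha}<\infty$ for all $\delta>0$;
\item[(H2)] $h_\alpha(x,y+sx,\lambda)=
e\big(s(\alpha+\frac12|\lambda|^2)\big)h_\alpha(x,y,\lambda)$ for $s\in\Zh$;
\item[(H3)] $\widehat{h(-1/\tau)}=(\tau/i)^{-d/2}h(\tau)$;
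\item[(H4)] for almost all $x$ and for every $T$, only finitely many
$h_\alpha(x,\cdot,\cdot)$ with $\alpha\le T$ are nonzero.
\end{enumerate}
As in (\ref{tail}), conditions (H1) and (H2) make $h(\tau)$ a holomorphic
function with values in $L^2(\GG\times V)$.

\begin{lem}\label{valence}
Let $h\in\cl H$. Suppose that on a set of $x$ of measure at least $1/2$, we
have $h_\alpha(x,\cdot,\cdot)=0$ for all $\alpha\le\kappa+1$. Then $h=0$.
\end{lem}

\begin{proof}[Proof of the Proposition]
Take the datum of Lemma~\ref{datum}. The fineness of $L+a\Z^2$ has two
consequences. First, if we fix $x$ modulo $n$ and $\lambda$ modulo $n\Lh$,
with $n$ standard, then $\xi$ is equidistributed in a coset of the fine
lattice $n(L+a\Z^2)$. Hence
\begin{equation}\label{equi}
J\longrightarrow\R^d\times\Zh^2\times V,\quad
(\xi,x)\longmapsto(\st\xi,\bar x,\bar\lambda)\quad\text{preserves measure.}
\end{equation}
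Second, the dual of $L+a\Z^2$ has no nonzero finite vector. Hence
\begin{equation}\label{nonst}
a^*v\bmod\Z^2\ \text{ is nonstandard for each standard $v\in L\otimes\Q$, $v\ne0$.}
\end{equation}
In particular, for distinct points of $J$ over the same $x$, the
frequencies $r(\xi,x)$ have a nonstandard difference. Note also that the
conditions $x\in X$ and $\bar x\in X$ differ by a null set, because
$\sum p^{-2}<\infty$.

\smallskip
\emph{Step 1: construction of $h$.}
For standard $m$, the group
\[
J_m:=\{(\xi,x,r(\xi,x)):\ \xi\in L\otimes\Q,\ \xi-ax\in m^{-1}\Lh\}
\]
is a regular scheme, and $(\bar x,\bar\lambda)$ identifies $\widehat{J_m}$
with $\Zh^2\times m^{-1}\Lh$. Let $\gamma_0=(0,\rho)$ with $\rho$ standard.
By (\ref{rxi}), the congruences (\ref{exact}) hold on a standard multiple
of $J_m$ with $S=1$ and $\xi_0=0$. By fineness, no other finite $S$ and
$\xi_0$ are possible. So by Lemma~\ref{rigid}, the series
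$q^{-\st|\xi|^2/2}u(x,r(\xi,x)+\rho)$ is almost everywhere a function of
$(\bar x,\bar\lambda)$. (This is trivial if it vanishes almost everywhere.)

Apply $\sigma_{\det(\bar x,\bar y)}$ to this series, multiply by
$e(\rho\cdot\bar y)$, and sum over $\rho$ modulo $(\Q/\Z)\bar x^\perp$. We
obtain a series $h=\sum h_\alpha q^\alpha$, with Borel coefficients on
$\GG\times V$, such that for almost all $(\xi,x)\in J$ with $x\in X$ and
all $\bar y\in Y_{\bar x}$,
\begin{equation}\label{defh}
h(\bar x,\bar y,\bar\lambda;\tau)=\sum e(\rho\cdot\bar y)\,q^{\alpha'-|\xi|^2/2}.
\end{equation}
Here the sum is over the terms $(\alpha',r(\xi,x)+\rho)$ at $x$ with
$\alpha'$ finite and $\rho$ standard. Each exponent $\alpha'-|\xi|^2/2$ is
congruent to $\rho\cdot x-|\lambda|^2/2$, so it is a standard rational
number. It is at least $-\kappa$, because by (\ref{equi}) we may take $\xi$
arbitrarily small. The values of $h_\alpha$ are cyclotomic integers, and
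\begin{equation}\label{hlaw}
h_\alpha(x,sx+ty,\lambda)=
e\big(s(\alpha+\tfrac12|\lambda|^2)\big)\,\sigma_th_\alpha(x,y,\lambda).
\end{equation}
This gives (H2). Integrating (\ref{umass}) over $x$ and using (\ref{equi})
and (\ref{nonst}), we get (H1).

\smallskip
\emph{Step 2: inner products.}
For standard $\phi,\phi'\in\cl S$ and $\tau\in\HH$, we claim that
\begin{equation}\label{inner}
\ip F{\Theta_\phi}_\tau\approx(2\operatorname{Im}\tau)^{-d/2}\ip{h(\tau)}\phi,
\qquad
\ip{\Theta_{\phi'}}{\Theta_\phi}_\tau\approx
(2\operatorname{Im}\tau)^{-d/2}\ip{\phi'}\phi .
\end{equation}
Indeed, $\phi$ is a standard trigonometric polynomial in $y$. So by
(\ref{raman}), (\ref{tail}) and (\ref{defh}), we have for almost all
$(\xi,x)$
\[
\E_{y\in Y_x}F\,\overline\phi\;e(-r(\xi,x)\cdot y)\approx
q^{|\xi|^2/2}\,\E_{\bar y\in Y_{\bar x}}(h\overline\phi)(\bar x,\bar y,\bar\lambda).
\]
Multiply by $\overline{q^{|\xi|^2/2}}$, sum over $\xi$ and average over
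$x$. We may take standard parts inside, because the left side is bounded
by a function of $x$ of finite $L^2$ norm, and the Gaussian sums converge
uniformly in $x$. By (\ref{equi}), the factor $|q^{|\xi|^2/2}|^2$
integrates to $(2\operatorname{Im}\tau)^{-d/2}$. This proves the first
formula. The second follows in the same way, since distinct $\xi$
contribute infinitesimally by (\ref{raman}) and (\ref{nonst}).

Compare the first formula at $\tau$ and at $-1/\tau$. By (\ref{laws}) and
(\ref{poisson}), we get
$|\tau|^d\ip{h(-1/\tau)}\phi=\overline{(\tau/i)^{d/2}}\,\ip{h(\tau)}{\widehat\phi}$
for all $\phi$. This is (H3).

\smallskip
\emph{Step 3: the level of $h$ is finite.}
By (\ref{gap}) and (\ref{hlaw}), we have
$\|h_\alpha\|_1\le\|h_\alpha\|_2^2$. So $h(-1/\tau)$ is bounded in
$L^1(\GG\times V)$ for $\tau\in\Omega$. By (H3), $h(g,\cdot\,;\tau)$ is
therefore the Fourier transform of a function on $V$ whose $L^1$ norm is
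integrable over $\GG\times\Omega$. By dominated convergence, for almost all
$x$ the map
\[
V\longrightarrow L^1(Y_x\times\Omega),\qquad
\lambda\longmapsto h(x,\cdot,\lambda;\cdot)
\]
agrees almost everywhere with a continuous map vanishing at infinity. We
recover $h_\alpha$ from $h$ by averaging against characters in $s$ and
$\operatorname{Re}\tau$. This operator has norm at most $e^{2\pi\alpha}$,
and it depends on $\lambda$ only through the locally constant function
$e(|\lambda|^2/2)$. So, by (\ref{gap}), the truncation
$\sum_{\alpha\le T}h_\alpha(x,\cdot,\lambda)q^\alpha$ is locally constant
and compactly supported in $\lambda$. It is therefore a finite sum
\begin{equation}\label{finsum}
\sum_j\psi_j(\lambda)\,e(\rho_j\cdot y)\,q^{\alpha_j},
\end{equation}
where the $\psi_j$ are indicator functions of compact open sets. In
particular (H4) holds, and $h\in\cl H$.

Take $T=\kappa+1$. There are only countably many expressions
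(\ref{finsum}). So finitely many of them serve for all $x$ outside a set of
small measure, and we can approximate the sets on which they serve by
unions of residue classes. We obtain an $m$ and a finite series $h^0$, with
coefficients depending only on $g$ modulo $m$ and lying in $\cl V_m$, which
equals the truncation of $h$ for all $x$ outside a set of measure $1/4$.

Let $\pi_m$ be the orthogonal projection of $L^2(V)$ onto $\cl V_m$, and
let $g_0\in\GG$ be congruent to $1$ modulo $m$. The operators
$h\mapsto\pi_mh$ and $h(g)\mapsto h(g_0g)$ preserve $\cl H$ and fix $h^0$.
So Lemma~\ref{valence} applies to $h-\pi_mh$ and to $h(g_0g)-h(g)$, and
both vanish. Hence $h(\tau)$ lies in the finite dimensional space of maps
$\GL(\Z/m)\to\cl V_m$.

\smallskip
\emph{Step 4: conclusion.}
Expand $h=\sum h_j\phi_j$ in the basis of indicator functions of cosets.
Lemma~\ref{datum} shows that $h\ne0$. By (H2) and (H3), $h$ is a vector
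valued form of weight $-d/2$ for the tensor product of a permutation
representation of level $m$ and a dual Weil representation. Its exponents
are at least $-\kappa$. This gives (a). The family
$\sum h_j\Theta_{\phi_j}$ satisfies (\ref{laws}), by (\ref{poisson}), (H3),
(\ref{rxi}) and (\ref{hlaw}). This gives (b). Part (c) follows from
(\ref{inner}).

In particular, $\ip{F-P}P_\tau\approx0$ and
$\ip PP_\tau\approx(2\operatorname{Im}\tau)^{-d/2}\|h(\tau)\|^2$. These
relations hold uniformly on standard compact sets, by (\ref{mass}) and
Cauchy's estimate. The conjugates of $\eta^kP$ have a standard bound on
$\cl F$, so small neighbourhoods of the cusp contribute arbitrarily little
to the corresponding integrals. Integrating as in (\ref{norm}), we get
$\|F\|^2\approx\|F-P\|^2+\|P\|^2$ and $\st\|P\|>0$. This is (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gzero}]
Consider the class of those $F\in\cl O_k$ for which there are an $N$ and a
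homomorphism $b:\Gamma_0(N)\to\Q/\Z$ with $F^\gamma=e(b(\gamma))F$ for all
$\gamma\in\Gamma_0(N)$. We repeat the proof of Theorem~\ref{main} within
this class, with the level in place of $\ell$. It suffices to show that $P$
has standard level and transforms with the same character as $F$.

Put $P_\gamma:=e(-b(\gamma))P^\gamma$, and fix a standard $\tau$ with
$h(\tau)\ne0$. With respect to $\ip\cdot\cdot_\tau$, all $P_\gamma$ have
the same finite norm and the same noninfinitesimal inner product with $F$.
By Bessel's inequality, there is no infinite sequence of them with pairwise
infinitesimal inner products.

Suppose that $d>0$. The closure of $\Gamma_0(N)$ contains all matrices
$\operatorname{diag}(t,t^{-1})$. So by (\ref{nonst}), the orbit of
$a^*v\bmod\Z^2$ has infinite cardinality for each standard $v\ne0$. By
countable saturation, we can choose $\gamma_1,\gamma_2,\dots$ in
$\Gamma_0(N)$ such that $(a\gamma_i)^*v+(a\gamma_j)^*v'\notin\Z^2$ whenever
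$i\ne j$ and $(v,v')\in L^*\oplus L^*$ is standard and nonzero. Then
$(L\oplus L)+(a\gamma_i,a\gamma_j)\Z^2$ is fine, and (\ref{equi}) applies
to it. So for almost all $x$, the number $|\xi|^2-|\xi'|^2$ is not a
standard rational for any of the corresponding pairs $(\xi,\xi')$. Hence no
finite exponent of $P_{\gamma_i}$ at $x$ is congruent to a finite exponent
of $P_{\gamma_j}$. This gives
$\ip{P_{\gamma_i}}{P_{\gamma_j}}_\tau\approx0$, a contradiction.

So $d=0$ and $P^g=e(b_0\det g)h(g)$ for some $b_0\in\Q$. In particular, $P$
is invariant under $\Gamma(m)$ for a standard $m$. By (\ref{raman}), we have
$\ip{P_\gamma}{P_{\gamma'}}_\tau\approx0$ unless $b(\gamma)-b(\gamma')$ is
standard. So the image of $b$ is finite modulo standard elements, and
therefore every $b(\gamma)$ is standard. Thus the unitary operator which
sends a function $\Theta(g)$ to $e(-b(\gamma)\det g)\Theta(\gamma g)$
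permutes the $\Theta_\phi$ with $\phi$ standard. It also fixes $F$. Hence
$P_\gamma$ satisfies (c) as well, and (\ref{inner}) gives $P_\gamma=P$.

The last assertion holds because the forms with coefficients in $\Z$ are
discrete in a finite dimensional space of modular forms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{polar}]
We may assume that the constant term of $F$ at $\infty$ is $0$. Then $F$ is
determined by its principal parts, so it is fixed by
$\operatorname{Aut}(\mathbb C/\Q^{\mathrm{ab}})$. Choose $N\ge3$ such that
$F$ has level $N$ and coefficients in $\Q(\zeta_N)$.

We show that $F\in\cl O_{24n}$. Let $\mathfrak o$ be a localization of
$\Z[\zeta_N]$ at a maximal ideal, with uniformizer $\varpi$. The expansions
of $F$ have bounded denominators. Let $l\ge0$ be minimal such that all
expansions of $F_1:=\varpi^lF$ have coefficients in $\mathfrak o$, and
suppose that $l>0$. The polynomial
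$\prod_{\gamma\in\SL(\Z/N)}(Z-F_1\circ\gamma)$ has coefficients in
$\mathfrak o[j]$. Modulo $\varpi$ they have no pole, so they are constant.
Thus $F_1$ is regular on the normalization of
$\operatorname{Spec}\mathfrak o[j]$ in the function field of level $N$, and
it takes only finitely many values on the special fibre. Its expansion at
$\infty$ reduces to a constant, which must be $0$. The special fibre is
connected, since its components meet at the supersingular points
\cite[Theorem~13.7.6]{KM}. So $F_1$ vanishes on it, contrary to the
minimality of $l$.

It remains to bound the norm. Let $\psi$ be a smooth cutoff with $\psi=0$
below height $1$ and $\psi=1$ above height $2$. For $t\in\Zh^\times$, let
$\Phi_t$ be the function on $\Gamma(N)\backslash\HH$ obtained by
multiplying the principal part of $\sigma_tF$ at each cusp by $\psi$. Then
$\sigma_tF-\Phi_t$ is bounded, and its Laplacian is $O_n(1)$ everywhere.
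Selberg's bound $\lambda_1\ge3/16$ for the Laplacian on congruence
quotients \cite{Se} gives constants $c_t$ such that $\sigma_tF-\Phi_t-c_t$
has mean square $O_n(1)$. Taking constant terms above height $2$, we get
$\E_g|c_0(g)-c_{\det g}|^2\ll_n1$. Choose an $x$ for which the mean over
$Y_x$ is at most this average, and put $c:=c_0(x,y_0)$. This is a
cyclotomic integer with $\E_t|\sigma_tc-c_t|^2\ll_n1$. Hence $F-c$ lies in
$\cl O_{24n}$ and has norm $O_n(1)$, and Theorem~\ref{main} applies.
\end{proof}

\section{Proofs of the lemmas}\label{lems}

\begin{proof}[Proof of Lemma~\ref{rigid}]
For $v=(\xi,\gamma)\in I_\fin$, write $u(v)$ and $Q_0(v)$ for
$u(\gamma_0+\gamma)$ and $Q(\gamma_0+\gamma)$. In this proof, $x$ denotes
the first coordinate of $\gamma_0+\gamma$.

\smallskip
\emph{Step 1: trigonometric approximation.}
Fix a standard $n$. Choose successively a small $\eps$ and large $T$, $R$
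and $w$, all standard. Since $x$ has bounded density on $I_{\le n}$, the
functions $u$, $u_{T,W}$ and $\widehat m_{x,t,\tau}$ of Corollary~\ref{FS}
are then arbitrarily close in measure on the part of $I_{\le n}\times\Pi$
where $x\in X$. We may replace $\tau$ by the nearest point of a finite net,
because $u_{T,W}$ is uniformly Lipschitz in $\tau$ for $x\in X(T,R)$. By
random sampling, each $\widehat m$ is within $O(\|m\|l^{-1/2})$ in
$L^2(I_{\le n})$ of a combination of $l$ characters whose coefficients have
$\ell^1$ norm at most $\|m\|$. By the Borel--Cantelli lemma, we get finite
sums
\[
A_n(v,t,\tau)=\sum_ja_{nj}(\bar x,t,\tau)\,\st\chi_{nj}(v)
\]
which converge to $u$ almost everywhere on $I_\fin\times\Pi$. Here the
$\chi_{nj}$ are internal characters of $I$, the $a_{nj}$ are standard Borel
functions which vanish for $\bar x\notin X$, and $\sum_j|a_{nj}|$ has mean
at most $C_1$. By Fatou's lemma,
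\begin{equation}\label{fatou}
\omega(\bar x,t,\tau):=\liminf_n\sum_j|a_{nj}(\bar x,t,\tau)|
\quad\text{is integrable.}
\end{equation}

\smallskip
\emph{Step 2: a locally compact model.}
The characters $e(\ip{\xi'}\xi)$ with $\xi'$ finite form a subgroup $\cl R$
of the internal dual of $I$. Since $\Lambda$ is fine, such a character
determines $\xi'$. So $\cl R$ is divisible and torsion free. It therefore
has a complement, and this complement contains all characters of standard
finite order. Let $\cl C$ be the countable subgroup of the complement
generated by these characters, and by the components of the $\chi_{nj}$ and
of $\chi_0:=e([\gamma_0,\cdot\,])$. Let $Z$ be the compact dual of $\cl C$
and let $Z^\circ$ be its identity component. Then $Z/Z^\circ=\widehat I$.
Put $H:=\R^d\times Z$ and $H^\circ:=\R^d\times Z^\circ$. Taking standard
parts defines a homomorphism $\Phi:I_\fin\to H$.

We claim that $\Phi$ carries $\mu$ to a Haar measure. Let
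$\psi\in C_c^\infty(\R^d)$ be standard and let $1\ne\chi\in\cl C$. If
$\chi$ is nontrivial on $K$, then $\int\psi(\xi)\chi\,d\mu=0$. Otherwise
$\chi=e(\ip{\xi'}\xi)$, where no point of $\xi'+\Lambda^*$ is finite. Then
Poisson summation shows that the integral is infinitesimal. For $\chi=1$,
the integral is $\approx(\mu(K)/\covol\Lambda)\int\psi$. This proves the
claim.

The element $\bar x$ depends only on the class of $\Phi(v)$ modulo
$H^\circ$. So the $A_n$ are functions on $H\times\Pi$, and $u=U\circ\Phi$
almost everywhere, where $U:=\lim A_n$.

Consider a coset of $H^\circ$ and a point $(t,\tau)\in\Pi$ such that
$\omega<\infty$ and $A_n\to U$ almost everywhere on the coset. Along a
subsequence, the $A_n$ are Fourier--Stieltjes transforms of measures on the
dual of $H^\circ$ with masses at most $\omega+o(1)$. Take a weak limit of
these measures and test against $L^1(H^\circ)$. It follows that $U$ agrees
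almost everywhere on the coset with a continuous function bounded by
$\omega$. By Fubini's theorem, (\ref{fatou}) and dominated convergence, we
may therefore modify $U$ on a null set so that
\begin{equation}\label{cont}
U:H\to L^1(\Pi)\ \text{ is continuous on almost every coset of $H^\circ$.}
\end{equation}

\smallskip
\emph{Step 3: the quadratic form.}
We have $u(v;\tau+1)=\st e(Q_0(v))\,u(v;\tau)$. So the function
$1_{u\ne0}\,\st e(-Q_0)$ factors through $\Phi$ almost everywhere. On each
$I_{\le n}$ it can thus be approximated in $L^1$ by combinations of
characters.

Let $v_1,\dots,v_d\in I$ lift a reduced basis $b_1,\dots,b_d$ of $\Lambda$,
and let $v_{d+1},\dots,v_{d+4}$ generate $K$ topologically. By hypothesis
and the last paragraph, there is a character $\chi$ such that $e(Q_0)\chi$
has a noninfinitesimal mean on a box $\{\sum n_jv_j:|n_j|\le N_j\}$. Here
$N_j\asymp1/|b_j|$ for $j\le d$, and $N_j$ is as large as we please for
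$j>d$. All $N_j$ are infinite.

We apply Weyl's method. Fix $i$ and $j$, possibly equal, and put
$\theta:=[v_i,v_j]$. Shift the box by $sv_i+s'v_j$ with $1\le s\le M$ and
$1\le s'\le M'$, where $M$ and $M'$ are small standard fractions of $N_i$
and $N_j$. This gives unimodular $A_s$ and $A'_{s'}$ with
$|\sum A_sA'_{s'}e(\theta ss')|\gg MM'$. For a small standard $\eps$,
Dirichlet's theorem gives a reduced fraction with denominator
$l\le\eps MM'$ within $1/(l\eps MM')$ of $\theta$. The large sieve
inequality, applied to blocks of at most $l/2$ consecutive values of $s$,
gives
\[
\Big|\sum A_sA'_{s'}e(\theta ss')\Big|^2\ll MM'\Big(\frac{MM'}l+M+M'+l\Big).
\]
So $l$ is finite. Hence there is a standard $l$ such that every
$l[v_i,v_j]$ is within $O(1/N_iN_j)$ of an integer. If $i>d$ or $j>d$, it
is an integer, because $[v_i,v_j]$ is rational and the corresponding side
may be taken much larger than its denominator.

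For $i,j\le d$, define $l\ip{b_i}{Sb_j}$ to be the representative of
$l[v_i,v_j]$ nearest to $0$. The symmetric matrix $S$ is finite, because
the basis is reduced. The quadratic form $Q(\gamma)-\frac12\ip\xi{S\xi}$ on
$I$, with values in $\R/\Z$, has a bilinear form which is killed by $l$. So
it is periodic modulo $2lI$ and vanishes on $2lI$. This is the first
congruence in (\ref{exact}). It follows that $\st e(Q_0)$ is a continuous
function on $H$. On each coset of $H^\circ$, it is a constant multiple of
$e(\frac12\ip\xi{\st(S)\xi})\chi_0$.

\smallskip
\emph{Step 4: integrality.}
Fix a typical coset of $H^\circ$. Consider its covering space which
consists of the pairs $(z,\alpha)$, where $z$ lies in the coset and
$\alpha\in\R$ satisfies $e(\alpha)=e(Q_0(z))$. By (\ref{cont}), the
function
\[
c(z,\alpha):=\int_i^{i+1}U(z)(\cdot\,,\tau)\,q^{-\alpha}\,d\tau\in L^1(\Zh^\times)
\]
is continuous on this space. For almost all $z$, it is the function
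$t\mapsto\sigma_tc$ attached to a cyclotomic integer $c$, and it vanishes
if $\alpha<-\kappa$. By (\ref{gap}), such functions form a closed discrete
set. So $c(z,\alpha)$ is locally constant.

Suppose that $\chi_0$ is nontrivial on $Z^\circ$. The dual of $Z^\circ$ is
torsion free. So there is a one-parameter subgroup $z_s$ of $Z^\circ$ with
$\chi_0(z_s)=e(s)$. Then $c(z+z_s,\alpha+s)$ is independent of $s$, and it
vanishes as $s\to-\infty$. Hence $u=0$ almost everywhere, contrary to the
hypothesis.

So the component of $\chi_0$ in $\cl C$ has finite order, which is the
second congruence in (\ref{exact}). Now $e(Q_0-\beta)$ is constant on each
coset of $H^\circ$. The coset is connected, so each coefficient
$c(z,\beta(\xi)+\alpha)$ of $q^{-\beta}U$ is constant on it. Thus
$q^{-\beta}U$ factors through $H/H^\circ=\widehat I$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{datum}]
\emph{Step 1: a regular scheme.}
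Let $\cl E$ be the graph in Corollary~\ref{prog}. Consider schemes $I$ with
two properties: the image of $I_{\le1}$ in $G$ has finite measure, and for
some $\gamma_0$ and some standard $n$, the image of $I_{\le n}$ meets
$\cl E-\gamma_0$ in a set of noninfinitesimal measure. One such scheme is
generated by $K$ and the elements $(\mathbf e_j/N_j,\gamma_j)$, in the
notation of Corollary~\ref{prog}. Choose one of minimal dimension $d$.
Every $I_{\le n}$ with $n$ standard is covered by finitely many translates
of $I_{\le1}$, so its image also has finite measure.

The lattice $\Lambda$ is fine. Otherwise, omit a noninfinitesimal vector
from a reduced basis. The remaining vectors define a subscheme of dimension
$d-1$. Finitely many of its cosets cover $I_{\le n}$, which contradicts
minimality.

The map $I_\fin\to G$ is injective. Otherwise, $I$ contains an element
$(\xi,0)$ with $\xi$ finite and nonzero. Projecting $\R^d$ along $\xi$
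gives a scheme $I'$ of dimension $d-1$. The image of $I'_{\le1}$ in $G$
lies in that of $I_{\le1+|\xi|}$, which again contradicts minimality.

So $\mu(I_{\le1})$ is finite and not infinitesimal. As $\cl E$ is a graph,
the set of $x$ covered by $I_{\le n}$ has noninfinitesimal measure. Over
each such $x$, there are at least $\#I^0_{\le n'}$ points of
$I_{\le n+n'}$. Hence $\#I^0_{\le n'}$ is finite for all standard $n'$, and
$I$ is regular. Finally, $u\ne0$ at every point of $\cl E$ with tame $x$,
because no subsum of terms vanishes. So Lemma~\ref{rigid} applies to $I$
and $\gamma_0$.

\smallskip
\emph{Step 2: positivity.}
Suppose that $(\xi,0,\rho)\in I_\fin$ with $\rho$ standard. A standard
multiple of this element maps to $0\in G$, so $\xi=0$. Hence at most
$\#I^0_{\le0}$ points of $I_\fin$ give the same summand in (\ref{umass}).
By (\ref{gap}) and (\ref{umass}), the set of points of $I_\fin$ at which
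$u(\gamma_0+\gamma)$ has an exponent at most $T$ has finite measure, for
every standard $T$. By Lemma~\ref{rigid} and Step~2 of its proof, all
sublevel sets of $\beta$ have finite Lebesgue measure. So $\st S$ is
positive definite. We change coordinates by $S^{1/2}$ and assume that
$S=1$.

\smallskip
\emph{Step 3: the datum.}
Give $\R^d\times G$ the quadratic form $Q(\gamma)-\frac12|\xi|^2$, with
values in $\R/\Z$. By (\ref{exact}), the group $I':=m^2I$ is isotropic, and
it is orthogonal to $(\xi_0,\gamma_0)+I$. By regularity, $x(I)$ has finite
index in $\Zh^2$. Counting points in large balls gives
\[
\frac{\mu(K)}{\covol\Lambda}=
\frac{\#I^0_{\le0}}{[\Zh^2:x(I)]\cdot\covol\xi(I^0)}.
\]
So the lattice $L:=\xi(I'^0)=m^2\xi(I^0)$ has finite covolume. It is even,
because $Q$ vanishes where $x=0$. There are only finitely many isometry
classes of integral lattices of given rank and bounded covolume. So after a
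rotation, $L$ is standard. We have $\Lambda\subset L\otimes\Q$.

Choose a standard $n$ and elements $v_j=(\xi_j,n\mathbf e_j,r_j)\in I'$ for
$j=1,2$. Define $a$ by $a\mathbf e_j:=\xi_j/n$. Since $I'$ is isotropic, we
have modulo $1$
\[
nr_j\cdot\mathbf e_j\equiv\tfrac12|\xi_j|^2,\qquad
nr_1\cdot\mathbf e_2+nr_2\cdot\mathbf e_1\equiv\ip{\xi_1}{\xi_2},
\]
and $nr=na^*\xi$ for all $(\xi,0,r)\in I'$. Choose a rational matrix $D$
with $D+D^*=a^*a$ and
$n^2D\mathbf e_1\cdot\mathbf e_2\equiv nr_1\cdot\mathbf e_2$. Then
$nr_j=n^2D\mathbf e_j$ in $(\Q/\Z)^2$ for $j=1,2$. So $I'$ contains the
elements
\[
(\lambda',0,a^*\lambda')\quad(\lambda'\in nL)
\qquad\text{and}\qquad(ax',x',Dx')\quad(x'\in n^2\Z^2).
\]
Let $(\xi,x,r)\in(\xi_0,\gamma_0)+I_\fin$. Orthogonality to the first
family gives $\xi\in L\otimes\Q$ and $\xi-ax\in n^{-1}\Lh^*$. So
$(\xi,x)\in J$. Orthogonality to the second family gives
$n^2(r-r(\xi,x))=0$. So $\rho:=r-r(\xi,x)$ takes only finitely many values,
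all standard, and one of them is as required. Taking differences, we also
see that $\Lambda\subset n^{-1}L^*+a\Z^2$. Hence $L+a\Z^2$ contains a
standard multiple of $\Lambda$, and it is fine.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{valence}]
For almost all $g$, the series $h'(g;\tau):=\eta(\tau)^dh(g,\cdot\,;\tau)$
is holomorphic in $\tau$, with values in $L^2(V)$. So
$\ell(g,\tau):=\log\|h'(g;\tau)\|$ is subharmonic in $\tau$. By (H2) and
(H3), we have $\ell(g\gamma,\tau)=\ell(g,\gamma\tau)$ for
$\gamma\in\SL(\Z)$.

Suppose that $h\ne0$. The set of $g$ with $h'(g)\ne0$ is invariant under
$\SL(\Z)$, which is dense in $\SL(\Zh)$. So up to a null set, it is defined
by a condition on $\det g$, and $x$ is uniformly distributed on it. Let
$\E$ denote the mean over this set. By (H4), $h'(g)$ has a least exponent
$o(g)$. We have $o(g)\ge-\kappa$ always, and $o(g)>\kappa+1$ with
probability at least $1/2$. Hence
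\begin{equation}\label{pos}
\E\,o(g)>0.
\end{equation}

Put $g_s:=(x,y+sx)$. For $n\in\N$ and real $\beta\le o(g)$, define
\[
m_n^\beta(g,v):=\E_{s\in\Zh}\int_0^1
\max\big(\ell(g_s,p+iv)+2\pi\beta(v-1),\,-n\big)\,dp .
\]
By (H2), we have
$\|h'(g_s;\tau)\|=\|\sum e(\alpha s)h'_\alpha(g)q^\alpha\|$. For a finite
sum, $m_n^\beta$ is thus the mean over a circle of a function which is
subharmonic in a disc, so it is nonincreasing in $v$. This carries over to
$h'$ by $L^2$ convergence, because $\max(\log\|\cdot\|,-n)$ is Lipschitz.

Write $m_n:=m_n^0$ and $m_\infty:=\lim_nm_n$. Taking $\beta=-\kappa$, we get
\begin{equation}\label{dom}
m_n(g,2)-m_n(g,1)\le2\pi\kappa .
\end{equation}
Now take $\beta=o(g)$. Letting $v\to\infty$ bounds $m_n(g,1)$ from below in
terms of the leading coefficient of $h'(g)$. So $m_\infty(g,1)$ is finite.
Taking $v=2$, we get
\begin{equation}\label{slope}
m_\infty(g,2)-m_\infty(g,1)\le-2\pi o(g).
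\end{equation}

On the other hand, $\E\max(\ell(g,\tau),-n)$ is a continuous subharmonic
function on $\SL(\Z)\backslash\HH$. By Green's formula, the derivative of
its mean over the horocycle of height $v>1$ is the mass of its Laplacian
below that horocycle, which is nonnegative. So
$\E(m_n(g,2)-m_n(g,1))\ge0$. By (\ref{dom}), Fatou's lemma applies as
$n\to\infty$. Together with (\ref{slope}), it gives $\E\,o(g)\le0$. This
contradicts (\ref{pos}).
\end{proof}

\end{document}
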